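\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{mytheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bF}{\mathbb{F}_2}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\df}[1]{\emph{#1}}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\area}{area}

\begin{document}

\title[Patchworking and unstable cohomology]{Patchworking and the unstable cohomology of the moduli space of plane curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The reduced rational cohomology of the moduli space of smooth plane curves of degree $d$ vanishes in a range that grows with $d$. We show that it is exponentially large beyond that range. For large $d\not\equiv 1 \pmod 4$, the Betti number in the highest possible degree is at least $\exp(cd^2)$, for a constant $c>0$. The cycles are tori of curves close to a tropical limit. They are detected by the loci of real curves of prescribed isotopy type.
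\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivations}

Let $\cP_d\subset \bC P^{N-1}$ be the space of smooth plane curves of degree $d\geqslant3$, where $N=\binom{d+2}{2}$, and let $\cM_d:=\cP_d/\PGL_3(\bC)$ be their moduli space. It is an affine variety of dimension
\[ n:=N-9,\]
so its cohomology vanishes above degree $n$. By a theorem of Peters and Steenbrink \cite{PS}, the rational cohomology of $\cP_d$ is the tensor product of those of $\cM_d$ and $\PGL_3(\bC)$.

This cohomology has been computed in small degree. For $d=4$ there is a single class of positive degree, and it lies in degree $n=6$, see \cite{Loo,Vas}. Quintics are treated in \cite{Gor}. For general $d$, Tommasi \cite{Tom} proved the topological counterpart of the stabilisation theorem of Vakil and Wood \cite{VW}: one has $H^k(\cM_d,\bQ)=0$ for $0<k<(d+1)/2$.

There remains the question of how much rational cohomology lies outside the stable range. For the moduli space of all curves of genus $g$, the unstable part is very large \cite{HZ}, and Chan, Galatius and Payne \cite{CGP} found exponentially many classes in the single degree $4g-6$. For plane curves, we know of no earlier result giving even one rational class of positive degree for infinitely many $d$.

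\subsection{Main results}

\subsubsection{Growth of the cohomology}

\begin{mytheorem}\label{thm:main}
Let $d\geqslant7$ and $d\not\equiv1\pmod4$. Then $H^n(\cM_d,\bQ)\neq0$. Moreover, there is a constant $c>0$ such that, for all sufficiently large such $d$,
\[ \dim H^n(\cM_d,\bQ)\;\geqslant\;\exp(c\,d^2).\]
\end{mytheorem}

Thus the top Betti number grows at least exponentially with the genus $g=\binom{d-1}{2}$. The discriminant has degree $3(d-1)^2$, so the Milnor--Thom inequality \cite{Mil} and \cite{PS} bound the total Betti number of $\cM_d$ by $\exp(O(d^2\log d))$. The power of $d$ in Theorem \ref{thm:main} is therefore optimal.

\subsubsection{Isolated patchworks}

Viro's method associates a smooth real plane curve to a convex triangulation with signs at its vertices. In Section \ref{sec:prereq} we fix the triangulation near the boundary of the Newton triangle and impose nine conditions on the signs. We call a pair $(T,s)$ normalised in this way a \df{patchwork}. An oval is \df{empty} if it surrounds no other oval.

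\begin{definition}
A patchwork $(T,s)$ has \df{size} $(b,e)$ if its real curve has $b$ components, exactly $e$ of which are empty ovals. It is \df{isolated} if no other patchwork on $T$ has the same size.
\end{definition}

Theorem \ref{thm:main} follows from the next two statements, together with the fact that Harnack's patchwork is isolated.

\begin{mytheorem}\label{thm:pairing}
Let $d\geqslant7$ and $d\not\equiv1\pmod4$, and fix $(b,e)$. The dimension of $H^n(\cM_d,\bQ)$ is at least the number of isotopy types in $\bR P^2$ of isolated patchworks of degree $d$ and size $(b,e)$.
\end{mytheorem}

\begin{mytheorem}\label{thm:many}
There is a constant $c>0$ such that, for every large $d$, there exist at least $\exp(c\,d^2)$ isolated patchworks of degree $d$ that have the same size and pairwise distinct isotopy types.
\end{mytheorem}

\subsection{Techniques and perspectives}

Rotating the coefficients of a Viro polynomial gives a compact torus of dimension $n$ in $\cM_d$. The real curves of a given isotopy type form a closed cycle of complementary dimension. The two meet at the patchworks of that isotopy type, so their intersection number is a sum of signs. For an isolated patchwork the sum has only one term.

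The pairing of tori with real chambers is familiar for hyperplane arrangements \cite{VG}. The passage from triangulations to moduli of graphs is studied in \cite{BJMS}, and maximal real smoothings of graph curves in \cite{BBR,KSV}. Orevkov and Kharlamov \cite{OK} showed that there are $\exp(\Theta(d^2))$ isotopy types of real curves of degree $d$, and we follow them in obtaining many types from nests of ovals at many scales. The new requirement here is that the signs be recoverable from the isotopy type. We meet it with large subgraphs $K_{2,m}$ in the triangulation. Twisting one of them creates $m$ non-empty ovals and costs only two components. This effect is the one behind the counterexamples of Itenberg \cite{It} and Haas \cite{Ha1} to the Ragsdale conjecture. We show that, in our triangulations, nothing else is as economical.

We do not settle the degrees $d\equiv1\pmod4$. For these the real locus need not be orientable, and this is the only place where the congruence is used. We also leave aside the factor $\log d$ in the upper bound, and hypersurfaces of higher dimension.

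\tableofcontents

\section{Prerequisites}\label{sec:prereq}

Throughout the text, $d\geqslant7$.

\subsection{Triangulations}

Let $\Delta$ be the triangle with vertices $(0,0)$, $(d,0)$, $(0,d)$, and let $A:=\Delta\cap\bZ^2$. Denote by $A^\circ$ the set of its $g$ interior lattice points and by $\Delta^\circ$ their convex hull. A lattice triangulation is \df{primitive} if all its triangles have area $1/2$. It is \df{convex} if its triangles are the domains of linearity of a convex function. The \df{standard} triangulation is cut out by the lines on which $x$, $y$ or $x+y$ is an integer.

\begin{definition}
A triangulation $T$ of $\Delta$ is \df{admissible} if it is primitive and convex, and is standard outside $\Delta^\circ$. We then denote by $T^*$ the triangulation of the sphere obtained from $T_{|\Delta^\circ}$ by joining a new vertex $\infty$ to every lattice point of $\partial\Delta^\circ$.
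\end{definition}

Let $\Lambda$ be an abelian group and $s:A\to\Lambda$. Let $e=[a,b]$ be an interior edge of $T$, with opposite vertices $c,c'$. There are unique integers $\alpha,\beta$ with $c+c'=\alpha a+\beta b$ and $\alpha+\beta=2$. Set
\[ \partial_es:=s(c)+s(c')-\alpha s(a)-\beta s(b).\]
This vanishes if and only if $s$ is \df{affine} on $\{a,b,c,c'\}$, that is, of the form $\lambda_0+x\lambda_1+y\lambda_2$. For an edge $e=[v,\infty]$ of $T^*$, we define $\partial_es$ as the sum of the $\partial_{e'}s$ over the edges $e'$ of $T$ joining $v$ to $\partial\Delta$.

Let $\bS(\Lambda)$ be the group of functions $s:A\to\Lambda$ that vanish at $(1,1)$, $(2,1)$, $(1,2)$ and satisfy $\partial_es=0$ for six edges $e$. These are
\[ [(1,0),(0,1)],\qquad [(0,2),(1,1)],\]
and their images under the rotation $(x,y)\mapsto(y,d-x-y)$ and its square. The two displayed edges determine $s(0,0)$ and $s(0,1)$ from the other values. Hence $\bS(\Lambda)\simeq\Lambda^n$. A \df{patchwork} is a pair $(T,s)$ with $T$ admissible and $s\in\bS(\bF)$.

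\begin{lemma}\label{lem:star}
Let $T$ be admissible, $s\in\bS(\Lambda)$ and $v\in A^\circ$.

-- a) If $\partial_es=0$ for all edges $e$ of $T^*$ at $v$, then $s$ is affine on the star of $v$ in $T$.

-- b) If $v$ is not a corner of $\Delta^\circ$, one edge may be left out of the hypothesis of a), provided that it is $[v,\infty]$ when $v\in\partial\Delta^\circ$.

-- c) If $\partial_es=0$ for all edges of $T^*$, then $s=0$.
\end{lemma}

\begin{proof}
Suppose that $v$ is not a corner of $\Delta^\circ$. The edges retained in b) link a chain of triangles that contains all the vertices of the star, and both a) and b) follow.

Suppose that $v=(1,1)$. The edges at $v$ in $\Delta^\circ$, together with $[(0,2),(1,1)]$, show that $s$ is affine on the star minus $(1,0)$. After subtracting this affine function, we find $\partial_{[v,\infty]}s=(1-1+1)\,s(1,0)$. This gives a), and the other corners are symmetric.

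For c), the stars of adjacent points of $A^\circ$ share a triangle. So $s$ is affine away from the corners of $\Delta$, and the definition of $\bS(\Lambda)$ gives $s=0$.
\end{proof}

\subsection{Patchworking}

Define the Harnack signs by $\eta(p)=-1$ if both coordinates of $p$ are even, and $\eta(p)=1$ otherwise. Given a patchwork $(T,s)$, reflect $T$ into the four quadrants. Give the copy $(\epsilon_1x,\epsilon_2y)$ of $p=(x,y)$ the sign $\epsilon_1^x\epsilon_2^y\,\eta(p)(-1)^{s(p)}$. In each triangle, join the midpoints of the edges whose ends have opposite signs. After identifying opposite boundary points, we obtain a curve $C(T,s)\subset\bR P^2$.

Let $\nu:A\to\bZ$ be a convex function inducing $T$. Viro's theorem states that, for small $t>0$, the polynomial $\sum_p\eta(p)(-1)^{s(p)}t^{\nu(p)}z^p$ defines a smooth real curve isotopic to $C(T,s)$, see \cite[Ch.~11]{GKZ}.

An edge $e$ is \df{twisted} if $\partial_es=1$. Let $L(s)$ be the Laplacian modulo $2$ of the graph of twisted edges of $T^*$. This is the symmetric matrix indexed by $A^\circ\cup\{\infty\}$ whose rows sum to zero and whose off-diagonal entry $(v,w)$ is $1$ exactly when $[v,w]$ is a twisted edge.

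\begin{proposition}\label{prop:laplace}
-- a) The curve $C(T,s)$ has $g+1-\rk L(s)$ components.

-- b) If the row of $L(s)$ at $v\in A^\circ$ is zero, then $C(T,s)$ has an empty oval surrounding a copy of $v$ and no other lattice point.
\end{proposition}

\begin{proof}
Consider the $g\times g$ matrix whose entry $(v,w)$ counts, modulo $2$, the twisted edges of $T$ containing both $v$ and $w$. The number of components is one more than the dimension of its kernel. This is \cite[\S7]{RS}, which builds on \cite{Ha2}. That matrix is $L(s)$ with the row and column of $\infty$ removed, and it has the same rank as $L(s)$. This proves a).

Under the hypothesis of b), $s$ is affine on the star of $v$ by Lemma \ref{lem:star}. The signs on the four copies of the star are then the Harnack signs, up to a global sign and a permutation of the quadrants. For each class in $(\bZ/2)^2$, there is a quadrant where the Harnack sign of that class is opposite to those of the three other classes. No neighbour of $v$ is in the class of $v$, so b) follows.
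\end{proof}

In particular, $C(T,s)$ has $g+1$ components only if $s=0$, by Lemma \ref{lem:star}-c). So Harnack's patchwork $(T,0)$ is isolated.

\section{Tori and real curves in the moduli space}

Write $G:=\PGL_3(\bC)$ and $G_\bR:=\PGL_3(\bR)$. Smooth plane curves of degree $d$ are stable in the sense of invariant theory, so $G$ acts properly on $\cP_d$, with finite stabilisers \cite{MFK}.

\subsection{The torus of a triangulation}

Let $T$ be admissible. A function $\nu$ inducing $T$ assigns the positive \df{length} $\ell_e:=\partial_e\nu$ to each edge of $T^*$.

\begin{lemma}\label{lem:asym}
We can choose $\nu:A\to\bZ$ so that no non-trivial automorphism of the dual graph of $T^*$ preserves the lengths.
\end{lemma}

\begin{proof}
The value $\nu(i+1,0)$, for $1\leqslant i\leqslant d-3$, enters the length of $[(i,1),(i+1,1)]$. It enters no other length, since its two contributions to each of $[(i,1),\infty]$ and $[(i+1,1),\infty]$ cancel. The same holds along the other sides. For a general $\nu$, every edge of $\partial\Delta^\circ$ therefore has a length shared by no other edge.

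The dual graph of $T^*$ is planar and $3$-connected. By Whitney's theorem, its automorphisms come from automorphisms of $T^*$. One that preserves lengths fixes the cycle $\partial\Delta^\circ$ pointwise. This cycle has one vertex on one side and at least three on the other, so $\infty$ is fixed. The automorphism then fixes a triangle pointwise and is the identity.
\end{proof}

Fix such a $\nu$. For $u\in\bS(\bC^*)$, set
\[ f_{t,u}:=\sum_{p\in A}m_p,\qquad m_p:=\eta(p)\,u(p)\,t^{\nu(p)}z^p.\]
We write $\partial_eu\in\bC^*$ multiplicatively.

\begin{proposition}\label{prop:torus}
For small $t>0$, the curves $f_{t,u}$ with $u\in\bS(S^1)$ are smooth, pairwise non-isomorphic and without non-trivial automorphisms. At each of them, the differential of $u\mapsto f_{t,u}$ maps the tangent space of $\bS(\bC^*)$ isomorphically onto a complement of the tangent space to the $G$-orbit in $\cP_d$.
\end{proposition}

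\begin{proof}
The function $\nu$ defines a toric degeneration of $\bC P^2$ over the $t$-line. Its special fibre is reduced, with one plane for each triangle $abc$ of $T$. On that plane, $f_{t,u}$ specialises to the line $m_a+m_b+m_c=0$.

Let $e=[a,b]$ be an interior edge with opposite vertices $c,c'$. The corresponding toric chart has coordinates $t$, $X=m_c/m_a$, $Y=m_{c'}/m_a$ and $Z=m_b/m_a\neq0$. In this chart, the family of curves is given by
\[ XY=\pm(\partial_eu)\,t^{\partial_e\nu}Z^\beta,\qquad 1+Z+X+Y+O(t)=0.\]
Here the other monomials are divisible by $t$, because they vanish on both components of the special fibre. Solving for $Z$, we see that the family near the node has the equation
\[ XY=\pm(\partial_eu)\,t^{\partial_e\nu}\big(1+O(X,Y,t)\big).\]
Mark the $3d$ points on the coordinate lines. We get a family of stable pointed curves. Its fibre at $t=0$, together with the coordinates $X,Y$ on the branches at each node, does not depend on $u$. In the Kuranishi space of this fibre, the parameter smoothing the node $e$ therefore pulls back to $(\partial_eu)\,t^{\partial_e\nu}(\kappa+O(t))$, with $\kappa$ a non-zero constant.

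Now forget the marked points and stabilise. The special fibre becomes a curve $C_0$ whose components are rational with three nodes each, and whose dual graph is that of $T^*$. The node $[v,\infty]$ comes from the chain of nodes given by the edges from $v$ to $\partial\Delta$. Its smoothing parameter is the product of theirs, up to a unit. So, in coordinates $(q_e)$ on the Kuranishi space of $C_0$ indexed by the edges of $T^*$, our family is given by
\begin{equation}\label{eq:q}
q_e=(\partial_eu)\,t^{\ell_e}\big(\kappa_e+O(t)\big),\qquad\kappa_e\in\bC^*.
\end{equation}
The error is holomorphic in $u$ and uniform on compact sets. For small $t\neq0$ all the nodes are smoothed.

By Lemma \ref{lem:star}-c), the homomorphism $u\mapsto(\partial_eu)_e$ is injective, hence an immersion. By \eqref{eq:q}, the map $u\mapsto(q_e)_e$ is an injective immersion on a neighbourhood of $\bS(S^1)$ for small $t>0$. The moduli of a curve are constant along its $G$-orbit, and $n+8=\dim\cP_d$. This proves the last assertion.

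Every isomorphism between fibres of a small Kuranishi family is induced by an automorphism of $C_0$, see \cite[Ch.~XI, \S6]{ACG}. Such an automorphism permutes the $q_e$ up to units. If it relates two of our curves for small $t$, then it preserves the lengths by \eqref{eq:q}. By Lemma \ref{lem:asym}, it fixes every node and every component, so it is the identity. This proves the first assertion.
\end{proof}

\subsection{The class of an isotopy type}

Let $\tau$ be an isotopy type and let $R_\tau\subset\bR P^{N-1}$ be the set of smooth real curves of type $\tau$. It is open and closed in the real locus of $\cP_d$. Consider the manifold and the map
\[ Y_\tau:=(G\times R_\tau)/G_\bR\longrightarrow\cP_d,\qquad[\gamma,f]\longmapsto\gamma f.\]

\begin{lemma}\label{lem:class}
This map is proper. If $d\not\equiv1\pmod4$, then $Y_\tau$ is orientable.
\end{lemma}

\begin{proof}
Suppose that $\gamma_jf_j$ converges in $\cP_d$. Then so does its conjugate $\bar\gamma_jf_j$. As the action is proper, the elements $\bar\gamma_j\gamma_j^{-1}$ stay in a compact set. The map $\gamma\mapsto\bar\gamma\gamma^{-1}$ is the standard closed embedding of the symmetric space $G/G_\bR$ in $G$. After changing representatives and passing to a subsequence, $\gamma_j$ converges. Then $f_j$ converges in $\cP_d$, hence in $R_\tau$.

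Since $G_\bR\simeq\mathrm{SL}_3(\bR)$ is connected, it suffices to orient $R_\tau$. If $d\equiv3\pmod4$, then $N$ is even and $\bR P^{N-1}$ is orientable. If $d$ is even, we can normalise the equation of a real curve to be negative on the non-orientable component of its complement. This lifts $R_\tau$ to the sphere $S^{N-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pairing}]
The map $Y_\tau\to\cP_d$ is a proper $G$-equivariant map of oriented manifolds, of real codimension $2(N-1)-(N+7)=n$. Its equivariant Poincar\'e dual is a class
\[ y_\tau\in H^n_G(\cP_d,\bQ)=H^n(\cM_d,\bQ),\]
where the equality holds because the action is proper with finite stabilisers. For $T$ admissible and $t$ small, the map $u\mapsto f_{t,u}$ on $\bS(S^1)$ defines a class $z_T\in H_n(\cM_d,\bQ)$. The pairing $\langle y_\tau,z_T\rangle$ is the intersection number of this torus with $Y_\tau$ in $\cP_d$.

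Suppose that $f_{t,u}=\gamma f$ with $f\in R_\tau$. Then $f_{t,u}$ is isomorphic to its conjugate $f_{t,\bar u}$. Proposition \ref{prop:torus} gives $u=\bar u$, and also $\gamma=\bar\gamma$ because the stabiliser is trivial. So the intersection points correspond bijectively to the $s\in\bS(\bF)$ for which $C(T,s)$ has type $\tau$.

At such a point, let $S$ be the tangent space to the real family $\{f_{t,u}:u\in\bS(\bR^*)\}$. Modulo the orbit directions, the tangent space to $\cP_d$ is $S\oplus iS$. That of $Y_\tau$ maps onto $S$, and that of the torus onto $iS$. The intersection is thus transverse, and
\[ \langle y_\tau,z_T\rangle=\sum_{s\,:\,C(T,s)\text{ has type }\tau}\pm1.\]
Let $(T_i,s_i)$ be isolated patchworks of the same size, with distinct types $\tau_i$. A patchwork on $T_j$ of type $\tau_i$ has that size, so it equals $(T_j,s_j)$. Hence $\langle y_{\tau_i},z_{T_j}\rangle=\pm\delta_{ij}$, and the classes $y_{\tau_i}$ are linearly independent.
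\end{proof}

\section{Construction of isolated patchworks}

We use three large constants, chosen in this order: an integer $M$, an integer $J$ and an even integer $W$. The degree $d$ is large compared with all three. Put
\[ h_j:=2^{(j+J)^2}\qquad(j\geqslant0),\]
and let $I$ be the largest index with $h_I\leqslant\sqrt d$.

\subsection{The triangulations}

A \df{row} of a polygon is the convex hull of its lattice points on a horizontal line. A \df{strip} is the convex hull of two consecutive rows. A primitive triangulation of a strip amounts to a shuffle of the unit segments of its two rows. We call it \df{balanced} if the segments are ordered by the relative positions of their midpoints in their rows, with ties broken arbitrarily. If the two lengths have ratio at most $3$, the degrees of the vertices in a balanced triangulation are bounded by an absolute constant.

\begin{definition}
A \df{band of level $j$} is a lattice trapezoid with horizontal bases and height $2h_j$ such that:

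-- its middle row has even ordinate,

-- each lateral side contains a lattice point at every integer height,

-- its shortest row has length $\ell\geqslant MWh_j/2$, and its longest row has length at most $2\ell$.
\end{definition}

Let $B$ be such a band and write $h=h_j$. After an integral horizontal shear and a translation, its left side is $\{0\}\times[-h,h]$. Let $m=m(B)$ be the largest even integer not exceeding $\ell/(2Wh)$. Then
\begin{equation}\label{eq:m}
m\geqslant M/4-2,\qquad 4Wh^2m\leqslant\area(B)\leqslant8Wh^2(m+2).
\end{equation}
Put $a_i:=Wi$ for $1\leqslant i\leqslant m$, with one exception. If $j=0$ and $i<m$ is even, put $a_i:=Wi+\lambda_{B,i}$, where the \df{label} $\lambda_{B,i}$ is any integer in $[0,W/2)$.

The \df{poles} of $B$ are $P=(0,h)$ and $Q=(0,-h)$. Its \df{middle vertices} are $u_i=(a_ih+1,0)$. Its \df{spokes} are the primitive segments $[P,u_i]$ and $[Q,u_i]$. They form a plane graph $K_{2,m}$ with $m$ faces: the outer face and the \df{lenses} $Pu_iQu_{i+1}$, for $1\leqslant i<m$. A lens is \df{odd} if $i$ is odd.

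The spokes and the middle row cut $B$ into $2(m+1)$ \df{panels}. Put $z:=h-|y|$. For $1\leqslant z\leqslant h-1$, the rows of the successive panels in either half of $B$ are
\[ [0,a_1z],\quad[a_1z+1,a_2z],\quad\dots,\quad[a_{m-1}z+1,a_mz],\]
followed by the segment from $a_mz+1$ to the right side. In each panel, these rows span a trapezoid, its \df{core}. The rest of the panel consists of two strips and one \df{sliver} along each adjacent spoke. The sliver to the right of $[P,u_i]$ is the triangle with apex $P$ and base $\{x=a_iz+1,\ 1\leqslant z\leqslant h\}$. The one to the left has apex $u_i$ and base $\{x=a_iz,\ 0\leqslant z\leqslant h-1\}$. The same holds for $Q$. A sliver has lattice height one, so it has a unique primitive triangulation.

We now choose the bands. Between the heights $d/4$ and $d/2$, slice $\Delta^\circ$ into as many bands of level $I$ as possible, consecutive ones being at distance $2$. Next, take any panel of a band of level $j\geqslant1$, and discard the rows within distance $Mh_{j-1}$ of its top or bottom. Slice the remaining part of its core in the same way into bands of level $j-1$.

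These slices are indeed bands. The width $w$ of the panel is a non-negative affine function of $y$ with maximum at least $Wh_j$. On the rows that we keep, $w\geqslant MWh_{j-1}$, and $w$ varies by at most $2w/M$ across a slice. The rows of the core have length between $w-2$ and $w$.

The proportion of the panel not covered by the new bands is $O(Mh_{j-1}/h_j+1/h_{j-1})$, with an absolute implied constant. We choose $J$ so that these proportions sum to less than $1/2$. The bands of level $I$ have total area at least $d^2/10$. Hence
\begin{equation}\label{eq:area}
\text{the bands of level $0$ have total area at least }d^2/20.
\end{equation}

Finally, triangulate all the slivers, and cut the rest of $\Delta^\circ$ along its rows into strips. A strip with a row reduced to a point has a unique primitive triangulation. In the other strips the two rows have ratio at most $3$, and we take a balanced triangulation. Outside $\Delta^\circ$ we take the standard one. We obtain a primitive triangulation $T_\lambda$, which depends on the collection $\lambda$ of all labels.

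\begin{lemma}
The triangulation $T_\lambda$ is convex, hence admissible.
\end{lemma}

\begin{proof}
We use successive regular refinements, see \cite[\S2.3]{DRS}. Suppose that $\nu$ is convex and piecewise linear, and that the restriction of $\mu:A\to\bR$ to each cell of $\nu$ comes from a convex function. For small $\varepsilon>0$, the heights $\nu+\varepsilon\mu$ subdivide each cell as $\mu$ does.

Start from the subdivision by the lines $x=1$, $y=1$, $x+y=d-1$, $y=d-2$ and $y=d-1$. Then alternate the following two operations.

-- On $\Delta^\circ$ or on a panel, take for $\mu$ a convex function of $y$ vanishing at the top and bottom. Let it break at the middle rows of the bands to be sliced there, and at every row not interior to one of these bands. This produces the half-bands and the strips. What remains of a panel consists of its slivers, cut by segments from their apices.

-- On the two halves of a band, take $\mu=\sum_i\max\big(0,(a_i+1/h)z-x\big)$. This vanishes on the bases of the band and produces its panels.

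In both cases, extend $\mu$ as a constant along rows from the lateral sides of $\Delta^\circ$ to those of $\Delta$, and by zero at all other lattice points. The only other cells affected are pieces of slivers and cells outside $\Delta^\circ$. The function $\mu$ is convex on them, and cuts them along edges of $T_\lambda$.

At the end, every cell is a primitive triangle or a strip. The strips between two consecutive heights are ordered from left to right, and their shuffles concatenate to a single shuffle. Proceeding upwards, assign real numbers to the horizontal unit edges so that they increase along each of these shuffles. Take $\mu$ with these numbers as its horizontal increments, choosing arbitrary increments on the segments crossed by a spoke. This last refinement gives $T_\lambda$.
\end{proof}

\begin{lemma}\label{lem:neighbours}
There is an absolute constant $D$ such that the following hold in $T^*_\lambda$.

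-- a) Two distinct vertices that are not the poles of one band have at most $D$ common neighbours.

-- b) The common neighbours of the poles of a band $B$ are its middle vertices and one further vertex $z_B$. If these poles lie on $\partial\Delta^\circ$, then $z_B=\infty$. Otherwise $z_B$ is a pole of higher level.

-- c) If $B$ has level $j$, then $z_B$ is the only neighbour of either pole of $B$ that is $\infty$ or a pole of level at least $j$.
\end{lemma}

\begin{proof}
We attach to certain vertices a set of lattice points, their \df{screen}. The screen of $\infty$ is $A\cap\partial\Delta^\circ$. The screen of $u_i$ consists of the points $x=a_iz$, $1\leqslant z\leqslant h-1$, in both halves of its band. The screen of a pole lies in its own half of the band. It consists of the points $x=a_iz+1$, $1\leqslant z\leqslant h$, for all $i$, and of the points $0\leqslant x\leqslant a_m$, $z=1$. All other screens are empty.

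Apart from the top triangle of $\Delta^\circ$, every edge of $T_\lambda^*$ belongs to a balanced strip or joins a vertex to a point of its screen. Each vertex lies in a bounded number of balanced strips and of screens. So all but a bounded number of the neighbours of a vertex lie in its screen.

Two bands are disjoint or nested. The screen of $\infty$, or of a vertex of a band strictly containing $B$, meets $B$ only along its lateral sides. A screen belonging to $B$ has at most one point on these sides. Two screens belonging to $B$ share at most one point, except that the screens of the two poles share the middle vertices. This proves a).

The left side of $B$ lies in the screen of exactly one vertex $z_B$, which is $\infty$ or a pole of higher level. The other neighbours of a pole of $B$ lie in its screen, or are joined to it within an adjacent strip. The former include no pole of level at least $j$. The latter are not poles, by the spacing of the bands, and are not adjacent to the opposite pole. This proves b) and c).
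\end{proof}

\subsection{The real curves}\label{sec:curves}

For a triangle $\delta$ of $T_\lambda$, let $\sigma(\delta)\in\bF$ be the number of odd lenses containing it. As each $m(B)$ is even, $\sigma$ changes exactly across the spokes. The ends of the spokes have even ordinate. There is therefore a function $s_\lambda\in\bS(\bF)$ with
\[ s_\lambda(x,y)=y\,\sigma(\delta)\quad\text{for every vertex $(x,y)$ of every triangle $\delta$.}\]
A vertex opposite to a spoke has odd ordinate, since the triangles are primitive. Hence the twisted edges are exactly the spokes. Let $k$ be the total number of bands.

\begin{proposition}\label{prop:curve}
The patchwork $(T_\lambda,s_\lambda)$ has size
\[ \Big(g+1-2k,\ \ g-\sum_B\big(m(B)+2\big)\Big).\]
For each face $F$ of the graph of spokes of a band, it has a non-empty oval $O_F$ running along a copy of $\partial F$ in one of the two quadrants $x>0$. Adjacent faces use different quadrants.
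\end{proposition}

\begin{proof}
The graphs of spokes of different bands are disjoint. For even $m$, the Laplacian of $K_{2,m}$ has rank $2$ over $\bF$. By Proposition \ref{prop:laplace}, there are $g+1-2k$ components. These include an empty oval for each of the $g-\sum(m(B)+2)$ points of $A^\circ$ that lie on no spoke.

Consider a quadrant with $x>0$. Points of class $(0,0)$ modulo $2$ are negative there, and points of class $(1,0)$ are positive. The vertices of odd ordinate of a triangle $\delta$ have a common sign, which changes with $\sigma(\delta)$ and with the quadrant. If this sign is positive, the curve in $\delta$ cuts off the vertex of class $(0,0)$, if there is one. If it is negative, the curve cuts off the vertex of class $(1,0)$, if there is one.

The poles of a band lie in one of these two classes, and its middle vertices in the other. Call a face $F$ \df{visible} in the quadrant if, in the triangles of $F$ at its four vertices, the class that is cut off is that of the poles. Visible and invisible faces alternate, and each face is visible in exactly one of the two quadrants.

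If $F$ is visible, the curve contains an arc around each pole inside $F$, and an arc around each of the two middle vertices outside $F$. These four arcs meet at the midpoints of the spokes and form an oval $O_F$. If $F$ is the lens $Pu_iQu_{i+1}$, then $O_F$ surrounds its interior lattice points, and in particular the empty oval around $u_i+(1,0)$. If $F$ is the outer face, then $O_F$ surrounds the ovals of the visible lenses. So no $O_F$ is empty.

We have now listed $g-2k$ components, and one remains. For odd $d$ it is the pseudo-line. For even $d$, take points of $A^\circ$ of classes $(0,0)$ and $(1,0)$ outside all bands. Their empty ovals lie outside all the $O_F$, and the regions around them have opposite signs. The last component must separate them, so it is not an empty oval.
\end{proof}

\subsection{Recovering the signs}

\begin{proposition}\label{prop:isolated}
If $M$ is large enough, the patchwork $(T_\lambda,s_\lambda)$ is isolated.
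\end{proposition}

The proof uses a standard count of neighbourhoods in planar graphs.

\begin{lemma}\label{lem:planar}
Let $L'$ be a matrix of rank $r$ over $\bF$, indexed by the vertices of a planar graph, whose non-zero off-diagonal entries correspond to edges. Then $L'$ has at most $7r$ distinct non-zero rows.
\end{lemma}

\begin{proof}
Let $S$ index a basis of the column space. A row is determined by its support in $S$. For a vertex outside $S$, this support is a set of neighbours. At most $r$ such sets have one element. Those with two elements are the edges of a simple planar graph on $S$, so there are at most $3r$ of them. If $a$ of the sets have three or more elements, Euler's formula for planar bipartite graphs gives $3a\leqslant2(a+r)$, so $a\leqslant2r$. It remains to add the $r$ rows indexed by $S$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:isolated}]
Let $(T_\lambda,s)$ have the same size and put $L:=L(s)$. By Propositions \ref{prop:laplace} and \ref{prop:curve},
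\begin{equation}\label{eq:rows}
\rk L=2k,\qquad\#\{v\in A^\circ:\text{row $v$ of $L$ is non-zero}\}\geqslant2k+\sum_Bm(B).
\end{equation}
Denote by $\mathbf e_v$ the standard basis vectors. Call a band \df{active} if one of its middle vertices has the row $\mathbf e_P+\mathbf e_Q$, where $P,Q$ are its poles. Let $k'$ be the number of active bands, and choose one such middle vertex $u$ in each.

View $L$ as a bilinear form, and consider the basis made of three groups of vectors:

-- the $\mathbf e_u$ of the active bands,

-- the $\mathbf e_P+\mathbf e_Q$ of the active bands, and the $\mathbf e_v$ of all vertices other than these $u$, $P$, $Q$,

-- the $\mathbf e_P$ of the active bands.

\noindent In this basis, $L$ takes the form
\[ \begin{pmatrix}0&0&\mathrm{Id}\\0&L'&*\\ \mathrm{Id}&*&*\end{pmatrix},\qquad\text{so that}\quad\rk L'=2(k-k').\]
The rows of $L'$ still sum to zero. Moreover, $L'$ satisfies the hypothesis of Lemma \ref{lem:planar} for the graph obtained from $T^*_\lambda$ by contracting the paths $PuQ$.

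Call $v\in A^\circ$ \df{plain} if it is neither a pole nor a middle vertex of an active band. By Lemma \ref{lem:neighbours}-b), a plain vertex is never adjacent to both poles of an active band. Its entries in the columns of the chosen vertices $u$ vanish, by symmetry. Its rows in $L$ and in $L'$ therefore have the same number of non-zero entries.

We claim that a non-zero row $\rho$ of $L'$ occurs for at most $4D+2$ plain vertices. The support of $\rho$ has at least two elements. Suppose that it contains two elements that are not the poles of one inactive band. Each of them stands for one or two vertices of $T_\lambda^*$. Any other plain vertex with row $\rho$ is a common neighbour of one of at most four pairs, and Lemma \ref{lem:neighbours}-a) gives the claim. In the remaining case, $\rho=\mathbf e_P+\mathbf e_Q$ for an inactive band. A plain vertex with this row would be a middle vertex of that band, with the same row in $L$. The band would then be active, so there is no such vertex.

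Put $C:=14(4D+2)$. By Lemma \ref{lem:planar}, at most $C(k-k')$ plain vertices have a non-zero row in $L$. Comparing with \eqref{eq:rows}, we get
\[ \sum_{B\text{ inactive}}m(B)\leqslant C(k-k').\]
Choose $M$ with $M/4-2>C$. By \eqref{eq:m}, all bands are then active.

It follows that $L'=0$ and that all plain vertices have zero rows in $L$. By \eqref{eq:rows}, every middle vertex has a non-zero row. As $L'=0$, this row is a sum of vectors $\mathbf e_P+\mathbf e_Q$. By Lemma \ref{lem:neighbours}-b), only the poles of its own band can occur. So $L(s)$ and $L(s_\lambda)$ have the same row at every point of $A^\circ$ that is not a pole.

Put $s':=s+s_\lambda$, so that $L(s')=L(s)+L(s_\lambda)$. Suppose that some pole has a non-zero row in $L(s')$, and take one, say $P$ in the band $B$, of lowest level. By Lemma \ref{lem:neighbours}-c), the only edge at $P$ that can be twisted for $s'$ is $[P,z_B]$. By Lemma \ref{lem:star}-b), $s'$ is affine on the star of $P$, so this edge is not twisted either. This is a contradiction. Hence $s'$ twists no edge of $T_\lambda^*$, and $s'=0$ by Lemma \ref{lem:star}-c).
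\end{proof}

\subsection{Counting the isotopy types}

\begin{proof}[Proof of Theorem \ref{thm:many}]
The bands and the numbers $m(B)$ do not depend on the labels. So the patchworks $(T_\lambda,s_\lambda)$ all have the same size, and they are isolated by Proposition \ref{prop:isolated}. It remains to count their isotopy types.

We may assume that $m(B)\geqslant18$. Then \eqref{eq:m} gives, for a band of level $j$,
\begin{equation}\label{eq:fraction}
\big(m(B)/2-1\big)\,Wh_j^2\geqslant\area(B)/20.
\end{equation}
By \eqref{eq:area}, there are at least $d^2/(400Wh_0^2)$ labels. Each of them takes $W/2$ values.

Let $\mathfrak T$ be the tree of non-empty ovals ordered by inclusion, with a root added. By the description in Section \ref{sec:curves}, it does not depend on $\lambda$. Consider a label $\lambda_{B,i}$ and the lens $F=Pu_{i-1}Qu_i$. The empty ovals inside $O_F$ correspond to the interior lattice points of $F$ in the class of $P$. Their number is a strictly increasing function of $\lambda_{B,i}$.

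An isotopy between the curves with labels $\lambda$ and $\lambda'$ induces an automorphism of $\mathfrak T$, and it preserves the number of empty ovals inside each oval. So $\lambda'$ is determined by $\lambda$ and that automorphism. Each isotopy type thus arises from at most $|\Aut\mathfrak T|$ collections of labels.

For a non-root vertex $O$ of $\mathfrak T$, let $\omega(O)$ be the number of children of its parent. Then $|\Aut\mathfrak T|\leqslant\prod_O\omega(O)$. Fix one of the two quadrants $x>0$. For a band $B$, let $j(B)$ be the lowest level of a visible lens containing $B$, or $I+1$ if there is none.

A lens of level $j\geqslant1$ has area $Wh_j^2$. By \eqref{eq:m}, its oval surrounds at most $\sum_ih_j^2/(4h_i^2)\leqslant h_j^2$ non-empty ovals. The whole tree has at most $d^2\leqslant h_{I+1}^4$ vertices. Hence every oval $O$ attached to $B$ in this quadrant satisfies
\[ \omega(O)\leqslant h_{j(B)}^4.\]

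By \eqref{eq:fraction}, the visible lenses cover at least one twentieth of every band of positive level. Descending from level $i+r$ to level $i$, we see that the bands of level $i$ with $j(B)=i+r+1$ have total area at most $(19/20)^rd^2$. By \eqref{eq:m}, they carry at most $(19/20)^rd^2/(4Wh_i^2)$ ovals $O_F$. Summing over both quadrants, and allowing for the one remaining component, we obtain
\[ \log|\Aut\mathfrak T|\leqslant2\log d+\frac{2d^2}{W}\sum_{i,r\geqslant0}\Big(\frac{19}{20}\Big)^r\frac{\log h_{i+r+1}}{h_i^2}.\]
The series converges, because $\log h_j$ is quadratic in $j$. Its sum $\Sigma$ does not depend on $W$ or $d$. The logarithm of the number of isotopy types is therefore at least
\[ \frac{d^2}{W}\left(\frac{\log(W/2)}{400\,h_0^2}-2\Sigma\right)-2\log d.\]
We choose $W$ so that the bracket is positive, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
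Theorem \ref{thm:pairing}, applied to Harnack's patchwork on the standard triangulation, gives the non-vanishing. Applied to the patchworks of Theorem \ref{thm:many}, it gives the exponential bound.
\end{proof}

\end{document}
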